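\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\dd{\,{\rm d}}
\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\RR{\mathbb{R}}
\def\1{\mathbf{1}}
\def\bo{\bar\omega}
\def\bp{\bar\psi}
\def\bu{\bar u}
\def\lt{\mathsf{l}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
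\numberwithin{equation}{section}

\title{The viscous vortex dipole at infinite Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two point vortices of opposite circulations generate a solution of the planar
Navier-Stokes equations that travels as a dipole while its cores spread. We
determine the limit of this solution as $\mathrm{Re}\to\infty$ on the diffusive
time scale, where the cores reach a fixed fraction of their separation and the
distance covered is proportional to $\mathrm{Re}$. The limit is a universal
one-parameter family of exact traveling waves of the Euler equations. Its
vorticity fills the region enclosed by the separatrix, vanishes outside, and
evolves by diffusion averaged along its own stream lines. We construct this
family and prove convergence in $L^1\cap L^2$ at an algebraic rate, uniformly on
an interval of length $\cO(\mathrm{Re})$. The inviscid part of the series found by
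Dolce and Gallay for shorter times is the asymptotic expansion of the limit at
zero aspect ratio.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Computations of counter-rotating vortex pairs in a slightly viscous fluid reveal
a simple scenario. After a short transient the flow is, at each instant, very
close to a traveling wave of the Euler equations. Viscosity only makes it drift
along a one-parameter family of such waves, and that family appears to be the
same at all large Reynolds numbers \cite{SJC,DR}. Since traveling waves come in
infinite-dimensional families, this is a selection phenomenon. It takes place on
the diffusive time scale, during which each core performs a number of turns at
least proportional to the Reynolds number. Our aim is to identify the selected
family, and to prove that the selection occurs, for the dipole created by two
point vortices.

Let the vortices have circulations $\pm\Gamma$ and separation $d$, and let $\nu$
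be the viscosity. We measure lengths in units of $d/2$ and circulations in units
of $\Gamma$, and we set
\[
  \tau \,=\, \frac{4\nu t}{d^2}\,, \qquad \delta \,=\, \frac{\nu}{\Gamma}
  \,=\, \frac{1}{\mathrm{Re}}\,, \qquad x_* \,=\, (0,1)\,.
\]
The vorticity equation then reads
\begin{equation}\label{NS}
  \partial_\tau\omega + \frac1\delta\,u\cdot\nabla\omega \,=\, \Delta\omega\,,
  \qquad \omega\big|_{\tau=0} \,=\, \delta_{x_*}-\delta_{-x_*}\,,
\end{equation}
where $u$ is given by the Biot-Savart law. The solution is unique \cite{GG}, hence
odd in $x_2$, and we restrict it to the half-plane $\Pi=\{x_2>0\}$. The size of
the cores is $\sqrt\tau$. Writing $\xi=(x-x_*)/\sqrt\tau$ and
$G(\xi)=\frac1{4\pi}\e^{-|\xi|^2/4}$, we can state the result from which we start.

\begin{theorem}\label{thmDG}{\bf\cite{DG}}
Let $0<\kappa\le1$. If $\delta$ is small enough, there is a function $Z(\tau)$
such that
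\[
  \int_\Pi\Bigl|\,\omega\bigl(x+Z(\tau)e_1,\tau\bigr)-\frac1\tau\,G(\xi)\Bigr|\dd x
  \,\le\, C_\kappa\,\tau\,, \qquad 0<\tau\le\delta^\kappa\,.
\]
\end{theorem}

Dolce and Gallay also obtain an expansion to all orders in $\sqrt\tau$. On their
time interval the aspect ratio tends to zero with $\delta$, so the inviscid limit
is still a pair of point vortices. For fixed $\tau>0$ the problem changes in
nature. The cores are deformed by an amount independent of $\delta$, so a limit
must be an exact solution of the Euler equations and not an approximate one.
Moreover, vorticity diffuses up to the separatrix that bounds the fluid carried by
the dipole, and is then swept into a wake. This loss is smaller than any power of
$\tau$, and no term of the expansion detects it.

To describe the limit, let $\cG$ be the inverse of $-\Delta$ in $\Pi$ with
Dirichlet condition. A vorticity $\bo$ is a traveling wave of the Euler
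equations with speed $V$ if
\begin{equation}\label{TW}
  \bo \,=\, f(\bp)\,, \qquad \bp \,=\, \cG\bo - Vx_2\,,
\end{equation}
for some function $f$. We denote by $\av{q}(h)$ the time average of a function $q$
along the closed stream line $\{\bp=h\}$. The advection term has zero average,
and the impulse is conserved by \eqref{NS}. A slowly varying family of waves
should therefore satisfy
\begin{equation}\label{AV}
  \bigl\langle\partial_\tau\bo-\Delta\bo\bigr\rangle(h) \,=\, 0 \quad\text{for }\,
  0<h<\max\bp\,, \qquad \int_\Pi x_2\,\bo\dd x \,=\, 1\,.
\end{equation}
This is a nonlinear and nonlocal free boundary problem, since the stream lines
depend on the unknown. Our first result solves it starting from a point vortex.

\begin{theorem}\label{thmA}
There exist $\tau_0>0$ and a family $(\bo,V,f)$ of solutions of \eqref{TW},
indexed by $\tau\in(0,\tau_0]$ and even in $x_1$, with the following properties.
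\begin{itemize}
\item[i)] The set $A=\{\bp>0\}$ is bounded and filled with closed stream lines
around a single maximum. The function $f$ vanishes on $(-\infty,0]$, and it is of
class $C^1$ with $f'>0$ on $[0,\max\bp]$.
\item[ii)] The averaged equation \eqref{AV} holds.
\item[iii)] As $\tau\to0$, the inviscid series \eqref{series} of \cite{DG} are
asymptotic expansions of $\bo$ and $V$ to all orders. In particular
$\bo=\tau^{-1}G(\xi)+\cO(\tau)$ in $L^1(\Pi)$.
\end{itemize}
\end{theorem}

Our main result is that this family is the infinite Reynolds number limit of the
dipole.

\begin{theorem}\label{thmB}
There exist positive universal constants $\tau_0,\delta_0,c,C$ such that the
following holds for all $\delta\le\delta_0$. There is a continuous, piecewise
$C^1$ function $Z$ with $Z(0)=0$ such that the solution of \eqref{NS} satisfies
\begin{equation}\label{main}
  \bigl\|\omega\bigl(\cdot+Z(\tau)e_1,\tau\bigr)-\bo(\cdot,\tau)\bigr\|_{L^1\cap L^2(\Pi)}
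  +\bigl|\delta Z'(\tau)-V(\tau)\bigr| \,\le\, C\delta^c\,, \qquad 0<\tau\le\tau_0\,.
\end{equation}
\end{theorem}

\begin{remark}
In the original variables the time interval is $0<t\le\tau_0d^2/(4\nu)$, and the
error tends to zero uniformly on it. The limiting vorticity is Lipschitz but has a
corner along the separatrix, because $f'(0)>0$. By \eqref{AVa} below, its
circulation obeys
\begin{equation}\label{circ}
  \frac{\rm d}{{\rm d}\tau}\int_\Pi\bo\dd x \,=\, -f'(0,\tau)\int_\Pi\bo\dd x \,<\, 0\,,
\end{equation}
although $f'(0,\tau)$ is smaller than any power of $\tau$. The dipole thus loses
circulation at a rate that does not vanish with the viscosity, in diffusive units.
\end{remark}

\begin{remark}
The constants $\tau_0$ and $c$ given by the proof are small. The width of the
viscous layer along the separatrix suggests that the optimal exponent is $1/2$.
We make no claim about the continuation of $\bo$ beyond $\tau_0$.
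\end{remark}

Theorem~\ref{thmA} is obtained by correcting a resummation of the series of
\cite{DG}. We straighten the stream lines, which makes the problem analytic in
spite of the corner and of the hyperbolic stagnation points, and we solve it among
functions vanishing to high order at $\tau=0$. For Theorem~\ref{thmB}, we use
\cite{DG} up to time $\delta^\kappa$, and from then on a nonlinear energy-Casimir
functional adapted to $\bo$. Its derivative contains no factor $\delta^{-1}$, but
it contains terms that are linear in the perturbation, because $\bo$ solves the
diffusion equation only on average. The worst of them is carried by the
separatrix. We show that, after integration in time, it is bounded \emph{from
above} by quadratic quantities. This one-sided estimate is the key step, and it
spares us any analysis of the boundary layer or of the wake.

Averaging viscous terms along closed stream lines goes back to Prandtl and
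Batchelor \cite{Ba}. For a passive scalar it leads to the equation of
\cite{RY}, whose rigorous theory is found in \cite{FW}. A self-consistent
analogue was proposed for plasmas in \cite{GH}, and a formal slow-time theory of
dipoles is given in \cite{KKK}. We know of no published justification of such a
limit for a dipole. Viscous point vortices were described on bounded intervals of
advective time in \cite{Ga}. The method of \cite{DG} builds on \cite{GS1,GS2} and
has been extended to general pairs and to vortex crystals \cite{ZZ,DD}, again for
vanishing aspect ratio; see also \cite{DT} for self-similar triples. Among the
ideas we borrow are Arnold's functional \cite{Ar}, used here as a relative entropy
in the spirit of \cite{Da}, its one-sided version for nonnegative vorticity,
familiar from the inviscid stability of dipoles \cite{BNL,AC,LSZ}, and the
parametrization of steady flows by their vorticity distribution \cite{CS}.

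\section{The rescaled vorticity equation}\label{sec2}

In this section we fix the notation and collect what we need from earlier works.
Throughout the paper $\tau\le\tau_0$, and $\tau_0$ is decreased finitely many
times. Primes on functions of $h$ denote derivatives in $h$, and dots denote
derivatives in $\tau$. We write $a\lesssim b$ for $a\le Cb$, $a\approx b$ for
two-sided bounds, and $\lt=\log(1/\tau)$.

\subsection{The moving frame}

From now on $\omega$ denotes the vorticity in a frame with position $Z(\tau)$.
It solves \eqref{NS} in $\Pi$ and vanishes on $\partial\Pi$, and
\[
  u \,=\, (\partial_2\psi,-\partial_1\psi)\,, \qquad \psi \,=\, \cG\omega-Ux_2\,,
  \qquad U \,=\, \delta Z'\,.
\]
Let $I[\omega]=\int x_2\omega$ and $E[\omega]=\frac12\int\omega\,\cG\omega$, all
integrals being over $\Pi$ unless otherwise stated. For $\tau>0$ the solution is
smooth and rapidly decreasing. The mass $\int\omega\le1$ is nonincreasing, and
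\begin{equation}\label{apriori}
  0\le\omega\lesssim\frac1\tau\,, \qquad I[\omega]=1\,, \qquad
  \frac{\rm d}{{\rm d}\tau}E[\omega]=-\|\omega\|_2^2\,, \qquad
  \int_\tau^\infty\|\nabla\omega\|_2^2\lesssim\frac1\tau\,,
\end{equation}
uniformly in $\delta$; see \cite{CL} for the upper bound. We also use
\begin{equation}\label{Ebound}
  E[w] \,\lesssim\, \|w\|_2\,\|x_2w\|_1\,,
\end{equation}
which follows from Plancherel's theorem, because the odd extension of $w$
satisfies $|\hat w(\eta)|\lesssim|\eta|\,\|x_2w\|_1$.

\subsection{Averages along stream lines}

For a wave as in Theorem~\ref{thmA} we put $\bu=(\partial_2\bp,-\partial_1\bp)$ and
$m=\max\bp$. The stream line $\{\bp=h\}$ encloses an area $a(h)$ and a
circulation $M(h)$, and its period is $T(h)$. Thus
$T\av{q}=\oint q\,|\bu|^{-1}\dd s$. We define
\[
  k \,=\, \av{|\bu|^2}\,, \qquad b \,=\, \partial_\tau\bp+\bo\,, \qquad
  \beta \,=\, \av{b}\,,
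\]
so that $T=-a'$, $M=kT$, $M'=-Tf$ and $a_\tau=T\av{\partial_\tau\bp}$. The first
equation in \eqref{AV} is equivalent to
\begin{equation}\label{AVh}
  \cL f \,:=\, f_\tau-kf''+\beta f' \,=\, 0\,.
\end{equation}
If $\partial_\tau^a=\partial_\tau+\av{\partial_\tau\bp}\partial_h$ is the time
derivative at fixed area, it can also be written as
\begin{equation}\label{AVa}
  \partial_\tau^a f \,=\, T^{-1}(Mf')'\,.
\end{equation}

\subsection{The approximate solution}\label{ssec23}

We restate Proposition~3.2, Section~3.4 and Theorem~4.1 of \cite{DG} in our
variables.

\begin{theorem}\label{thmDG2}{\bf\cite{DG}}
There are real numbers $V_j$ and profiles $\Omega_j$, even in $\xi_1$ and with zero
mass and first moments, such that all derivatives of $\Omega_j/G$ grow at most
polynomially and the sums
\begin{equation}\label{series}
  \omega^E_n \,=\, \frac1\tau\Bigl(G+\sum_{j=2}^n\tau^{j/2}\Omega_j\Bigr)(\xi)\,,
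  \qquad V^E_n \,=\, \frac1{4\pi}+\sum_{j=4}^{n-1}\tau^{j/2}V_j
\end{equation}
have the following properties.
\begin{itemize}
\item[i)] There are similar sums $\omega_n^{NS},V_n^{NS}$, without leading terms or
symmetry, such that for $\omega=\omega_n^E+\delta\omega_n^{NS}$ and
$U=V_n^E+\delta V_n^{NS}$ the coefficients of $\delta^0$ and $\delta^1$ in
$\delta(\partial_\tau-\Delta)\omega+u\cdot\nabla\omega$ are $\cO(\tau^{(n-3)/2})$.
\item[ii)] Let $0<\kappa<1$, let $n$ be large, and then let $\delta$ be small. In a
suitable frame the solution of \eqref{NS} satisfies, for $0<\tau\le\delta^\kappa$,
\[
  \bigl\|(1+|x|)(\omega-\omega_n^E)\bigr\|_1+\|\omega-\omega_n^E\|_2+|U-V_n^E|
  \,\le\, C_{\kappa,n}\,\delta\,.
\]
\end{itemize}
\end{theorem}

Let $\cN$ be the convolution with $-\frac1{2\pi}\log|\xi|$ in $\RR^2$, and let
$W_0(\xi)=4|\xi|^{-2}(\e^{|\xi|^2/4}-1)$. Then $G=f_G(\cN G-\cN G(0))$ for a
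smooth function $f_G$ on $(-\infty,0]$, and $f_G'=1/W_0$ at corresponding points.
The next statement is \cite[Proposition~4.5]{GS2}, see also \cite{GS1}.

\begin{lemma}\label{lemGS}
There exists $\kappa_0\in(0,1)$ such that, for all $\Omega\in L^2(\RR^2,W_0\dd\xi)$,
\[
  \int_{\RR^2}\Omega\,\cN\Omega \,\le\, (1-\kappa_0)\int_{\RR^2}W_0\Omega^2
  +C\Bigl|\int_{\RR^2}\Omega\Bigr|^2+C\Bigl|\int_{\RR^2}\xi\,\Omega\Bigr|^2.
\]
\end{lemma}

The stream function of the point vortex pair is
\[
  \psi_P \,=\, \frac1{2\pi}\log\frac{|x+x_*|}{|x-x_*|}-\frac{x_2}{4\pi}\,.
\]
Its only critical points are the nondegenerate saddles $(\pm\sqrt3,0)$, and it is
the Green function of the bounded simply connected set $\{\psi_P>0\}\subset\Pi$.
We fix a large $R$ such that this set lies in $\{|x|<R\}$ and
$|\nabla\psi_P+e_2/(4\pi)|\le10^{-2}$ for $|x|\ge R$. Let $B_0\subset B$ be the
half-disks of radii $3R$ and $4R$.

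\begin{definition}
A family indexed by $\tau$ is \emph{tame} if each of its derivatives in $\tau$
(and in $x$, for smooth functions) is bounded by a negative power of $\tau$. It is
\emph{flat} if they are all $\cO(\tau^\infty)$. A tame analytic map between
Banach spaces is one that extends holomorphically to a ball of radius $\tau^C$,
with tame bounds there.
\end{definition}

By Borel's procedure we sum the series \eqref{series} into smooth functions
$\omega_0,V_0$, in such a way that $\sum\tau^{j/2}\Omega_j/G$ is an asymptotic
series in each $C^l$ norm with weight $\e^{-|\xi|}$. We then multiply $\omega_0$ by
a fixed radial cut-off, equal to one near $x_*$ and supported in $\{\psi_P>4\}$.
This is a flat modification. Let $\psi_0=\cG\omega_0-V_0x_2$ and
\[
  r=|x-x_*|\,, \qquad \varrho=r+\sqrt\tau\,, \qquad
  \psi_G=\psi_P-\frac1{4\pi}\int_{r^2/4\tau}^\infty\frac{\e^{-s}}{s}\dd s\,.
\]
Since the $\Omega_j$ have zero mass and first moments, we have in $B$
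\begin{equation}\label{symb}
  \bigl|\nabla^j\partial_\tau^l(\psi_0-\psi_G)\bigr| \,\lesssim\,
  \tau^{2-l}\varrho^{-2-j}\,, \qquad (\partial_\tau-\Delta)\psi_G=0\,.
\end{equation}
Away from $x_*$, the function $\psi_0$ is thus a small odd perturbation of $\psi_P$.
Near $x_*$, up to a constant, it differs from the radial function $(\cN G)(\xi)$ by
a term whose derivatives of order $j$ are $\cO(\varrho^{2-j})$. Hence $\psi_0$ has
two saddles on the axis and one other critical point $x_c$, a nondegenerate maximum
of value $m_0$. The set $A_0=\{\psi_0>0\}$ is filled with closed stream lines. On
$\{\psi_0=h\}$ with $h\ge1/2$,
\begin{equation}\label{scale}
  \varrho\approx\e^{-2\pi h}\,, \qquad T_0\approx\varrho^2\,, \qquad
  |\nabla\psi_0|\approx|x-x_c|/\varrho^2\,,
\end{equation}
and the flow is uniformly smooth and nondegenerate after dilation by $1/\varrho$.
A subscript $0$ always refers to $\psi_0$.

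To compare different times, we apply Lemma~\ref{lemdiv} to
$\psi_0\dot m_0/m_0-\partial_\tau\psi_0$. This gives a tame vector field $Y$,
supported in $\bar B$, with $|\nabla Y|\lesssim1/\tau$, whose flow preserves
$\psi_0/m_0$ on $\bar A_0$. By Gr\"onwall's lemma this flow and its inverse are
tame. \emph{In Sections~\ref{ssec31}--\ref{ssec33}, all spaces and operators are
transported to a fixed time by this flow, and their dependence on $\tau$ is
understood in that sense.} In particular $\av{\cdot}_0$ is tame.

Let $f_0=\av{\omega_0}_0$, which vanishes for $h\le3$. By
Theorem~\ref{thmDG2}\,i) at order $\delta^0$, the derivative of $\omega_0$ along
stream lines is flat. At order $\delta^1$ we use that $u_0\cdot\nabla q$ and
$v\cdot\nabla f_0(\psi_0)$ have zero averages, for any function $q$ and any
divergence-free field $v$. We conclude that
\begin{equation}\label{flat}
  \omega_0-f_0(\psi_0)\,, \qquad \av{\partial_\tau\omega_0-\Delta\omega_0}_0\,,
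  \qquad I[\omega_0]-1 \qquad\text{are flat.}
\end{equation}

\section{The limiting solution}\label{sec3}

We now prove Theorem~\ref{thmA}, together with the estimates needed later. In this
section all functions of $x$ are even in $x_1$, and their regularity is that of
their odd extension in $x_2$.

\subsection{The linearized stationary problem}\label{ssec31}

\begin{lemma}\label{lemlin}
Let $\cP\varphi$ be either $\varphi(x_c)$ or $\av{\varphi}_0(\psi_0)$. For
$g\in L^2(B)$ and $\iota\in\RR$, the system
\begin{equation}\label{lin}
  w=g+f_0'(\psi_0)(\varphi-\cP\varphi)\,, \qquad \varphi=\cG w-\mathsf{c}x_2\,,
  \qquad I[w]=\iota
\end{equation}
has a unique solution $(w,\mathsf c)\in L^2(B)\times\RR$. The solution operator is
tame, and
\begin{equation}\label{linest}
  \bigl\|f_0'(\psi_0)\,\nabla\bigl[\av{\varphi}_0(\psi_0)\bigr]\bigr\|_2
  \,\lesssim\, \tau^{-1/2}\bigl(\|g\|_2+|\iota|\bigr)\,.
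\end{equation}
\end{lemma}

\begin{proof}
A vertical displacement of the core is described by $\varphi_t=-\partial_2\psi_0$
and $w_t=f_0'(\psi_0)\varphi_t$. We have $\cP\varphi_t=0$ in both cases,
$\int w_t=0$, and $I[w_t]-1$ is flat. Up to a constant and a flat term,
$q_t=\cG w_t-\varphi_t$ involves only the mirror vortex, so it is uniformly bounded
in $H^2(\{r<1/2\})$. We write
\[
  w=g+sw_t+\tilde w\,, \qquad \int(x_2-1)\tilde w=0\,,
\]
and put $q=\cG g+sq_t$. The first equation becomes
$\tilde w=f_0'(\psi_0)(1-\cP)\tilde\varphi$, where
$\tilde\varphi=\varphi-s\varphi_t=\cG\tilde w-\mathsf cx_2+q$.

Constants are annihilated by $1-\cP$, and multiples of $x_2$ can be absorbed in
$\mathsf c$. We may thus assume that $q$ and $\nabla q$ have zero mean on
$\{|\xi|<1\}$. In the variable $\xi$ the Hessian of $q$ has $L^2$ norm at most
$\mathsf n=C\sqrt\tau(\|g\|_2+|s|)$. This controls $q$ in $H^2$ on every disk, with
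a constant growing polynomially in the radius.

Set $\Omega=\tau\tilde w$. The function $\tau f_0'(\psi_0)$ tends to $1/W_0$ with
uniform Gaussian decay, and the stream lines tend to circles. The mirror term in
$\cG\tilde w$ is a constant up to $\cO(\sqrt\tau\,|\xi|)$. So, in the space
$L^2((1+|\xi|)^8\dd\xi)\times\RR$, the operator acting on $\Omega$ and on the
rescaled speed $\tilde{\mathsf c}$ converges in norm to
\[
  (\Omega,\tilde{\mathsf c})\,\longmapsto\,\Bigl(\Omega-W_0^{-1}(1-\cP_*)
  (\cN\Omega-\tilde{\mathsf c}\,\xi_2)\,,\ \int_{\RR^2}\xi_2\Omega\Bigr)\,,
\]
where $\cP_*$ is the value at the origin or the angular mean. This operator is
Fredholm of index zero. Take an element of its kernel. Multiplying the nonradial
part $\Omega^\perp$ of the equation by $W_0\Omega^\perp$ and using
Lemma~\ref{lemGS}, we get $\Omega^\perp=0$, and then $\tilde{\mathsf c}=0$. If
$\cP_*$ is the angular mean, the radial part obviously vanishes. Otherwise
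$e=\cN\Omega-\cN\Omega(0)$ is a regular radial solution of $-\Delta e=e/W_0$ with
$e(0)=0$, and so $e=0$.

The limit is therefore invertible, and $(\Omega,\tilde{\mathsf c})=\cO(\mathsf n)$.
In particular $I[\tilde w]=\int\Omega=\cO(\mathsf n)$, so the condition
$I[w]=\iota$ determines $s$, with $|s|\lesssim\|g\|_2+|\iota|$. The inverse of a
tame operator is tame as soon as its norm is polynomially bounded. Finally
$\av\varphi_0=\av{\tilde\varphi}_0$, so by scaling the left-hand side of
\eqref{linest} is $\cO(\mathsf n/\tau)$.
\end{proof}

\subsection{Traveling waves near the approximate solution}\label{ssec32}

We introduce the spaces
\[
  X_0=L^2\bigl((0,m_0),T_0\dd h\bigr)\,, \qquad
  X_1=\bigl\{y\in X_0:\ y',\,k_0y''\in X_0,\ y(0)=0\bigr\}\,.
\]
Near $h=0$ we have $T_0\approx1/k_0\approx\log(1/h)$, so elements of $X_1$ are
$C^1$ on $[0,m_0)$. Near $x_c$ they correspond to radial $H^2$ functions in Morse
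coordinates. Thus $y(\psi_0)\1_{A_0}\in C^{1/2}$, and $X_1$ is the domain of the
self-adjoint operator $T_0^{-1}(M_0y')'$ with Dirichlet condition at $h=0$. We fix
a smooth nondecreasing function $\vartheta$, equal to $0$ for $h\le1$ and to $1$
for $h\ge2$.

\begin{lemma}\label{lemwave}
For $\|y\|_{X_1}\le\tau^C$ there are a traveling wave $(\bo,\bp,V)$ with
$I[\bo]=1$, a number $\mathsf m$, and a diffeomorphism $\Xi$ equal to the identity
outside $B$, such that $A=\Xi(A_0)$, $\bo=0$ outside $A$, and
\begin{equation}\label{straight}
  \bp\circ\Xi=\psi_0+\mathsf m\,\vartheta(\psi_0)\,, \qquad
  \bo\circ\Xi=(f_0+y)(\psi_0) \qquad\text{in }A_0\,.
\end{equation}
The quantities $V$, $\mathsf m$, and $\Xi,\ \bp\circ\Xi,\
(\nabla\bp)\circ\Xi\in C^{1,1/2}(\bar B)$ are tame analytic in $y$. At $y=0$ they
differ by flat terms from $V_0,0,\mathrm{id},\psi_0,\nabla\psi_0$. The operator
$\cR(y):\hat y\mapsto(\partial_y\bo[\hat y])\circ\Xi$ extends to a tame analytic
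map with values in the bounded operators from $X_0$ to $L^2$.
\end{lemma}

\begin{proof}
Take $w\in C^{1/2}$ supported in $\bar B$ and $\mathsf c\in\RR$. With the operator
$\cM$ of Lemma~\ref{lemdiv}, we set
\begin{gather*}
  \varphi=\cG w-\mathsf cx_2\,, \qquad \mathsf m=\varphi(x_c)\,, \qquad
  X=\cM\bigl(\varphi-\mathsf m\vartheta(\psi_0)\bigr)\,, \\
  \Xi=\mathrm{id}-X\,, \qquad \Psi=\psi_0+\varphi-X\cdot\nabla\psi_0\,, \qquad
  \bp=\Psi\circ\Xi^{-1}\,.
\end{gather*}
Near $\bar A_0$ we have $\Psi=\psi_0+\mathsf m\vartheta(\psi_0)$, and $\Psi<0$
elsewhere in $\Pi$. In the derivative of
$(\nabla\bp)\circ\Xi=(D\Xi)^{-\top}\nabla\Psi$, second derivatives of $X$ are
multiplied by $\nabla\Psi$, which equals $\nabla\psi_0$ near the critical points.
By Lemma~\ref{lemdiv}, the function $(\nabla\bp)\circ\Xi\in C^{1,1/2}$ is therefore
tame analytic in $(w,\mathsf c)$, and so is $(\Delta\bp)\circ\Xi\in C^{1/2}$. The
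impulse is determined by the behavior of $\bp$ at infinity, and equals
$I[\omega_0]+I[w]$. With $z=f_0+y$, we have to solve
\[
  -(\Delta\bp)\circ\Xi-z(\psi_0)\1_{A_0}=0\,, \qquad I[w]=1-I[\omega_0]\,.
\]
By \eqref{flat} the error at $(w,\mathsf c,y)=0$ is flat. To first order
$\bp=\psi_0+\varphi$, so the derivative of the first expression in $(w,\mathsf c)$
is $w-X\cdot\nabla\omega_0$. Up to a flat operator this is
$w-f_0'(\psi_0)(\varphi-\varphi(x_c))$. Lemma~\ref{lemlin} gives a tame inverse,
also in $C^{1/2}$ since $H^2\subset C^{1/2}$. The implicit function theorem now
applies.

Let $\hat\Psi$ be the variation of $\bp$ in the direction $\hat y$, composed with
$\Xi$. The variation of $\mathsf m=m-m_0$ is $\hat\Psi(x_c)$. Differentiating
\eqref{straight}, we obtain
\[
  -\Delta_\Xi\hat\Psi=\cR(y)\hat y=\1_{A_0}\Bigl(\hat y(\psi_0)+
  \frac{z'}{1+\mathsf m\vartheta'}(\psi_0)\,\bigl(\hat\Psi-\hat\Psi(x_c)
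  \vartheta(\psi_0)\bigr)\Bigr)\,, \qquad I[\Delta\hat\Psi]=0\,,
\]
where $\Delta_\Xi$ is the pulled back Laplacian. As $\Xi\in W^{2,3}$ and
$z'\in X_0$, this system is tame analytic in $y$ as a problem for
$\hat\Psi=\cG\hat w-\hat{\mathsf c}x_2$ with $\hat w\in L^2(B)$. It is a small
perturbation of \eqref{lin}, which proves the last claim.
\end{proof}

\subsection{Solving the averaged equation}\label{ssec33}

\begin{proposition}\label{propexist}
There is a curve $y(\tau)\in X_1$, which is $\cO(\tau^\infty)$ together with its
first three derivatives, such that the waves of Lemma~\ref{lemwave} satisfy
\eqref{AV}.
\end{proposition}

\begin{proof}
\emph{Step 1: Reduction to an evolution equation.} Along any curve $y(\tau)$ we
have $(\partial_\tau\bo)\circ\Xi=\cR(y)\dot y+\mathcal S(y)$. Here
$\mathcal S(y)\in L^2$ is the derivative at fixed $y$, which is tame analytic by
\eqref{straight}. With $J=\det D\Xi$, equation \eqref{AV} reads
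\begin{equation}\label{eqy}
  \av{J\,\cR(y)\dot y}_0 \,=\, \frac1{T_0}\Bigl(\frac{z'}{1+\mathsf m\vartheta'}
  \int_{\{\psi_0>h\}}J\,z(\psi_0)\dd x\Bigr)'-\av{J\,\mathcal S(y)}_0\,.
\end{equation}
The right-hand side is tame analytic from $X_1$ to $X_0$, and flat at $y=0$ by
\eqref{flat}. At $y=0$ the operator on the left is, up to a flat term,
$\mathsf K:\hat y\mapsto v=\av w_0$, where $w$ solves \eqref{lin} with
$g=\hat y(\psi_0)\1_{A_0}$, $\iota=0$ and $\cP\varphi=\varphi(x_c)$. The same $w$
solves \eqref{lin} with $g=v(\psi_0)\1_{A_0}$ and the other choice of $\cP$, and
\[
  \hat y \,=\, v-f_0'\bigl(\av\varphi_0-\varphi(x_c)\bigr)\,.
\]
As $\varphi\in H^2$, the last term lies in $X_1$. So $\mathsf K$ and
$\mathsf K^{-1}$ are tame on both $X_0$ and $X_1$. Hence \eqref{eqy} takes the form
$\dot y=\cF(\tau,y)$, with $\cF:X_1\to X_0$ tame analytic and $\cF(\tau,0)$ flat.

\smallskip\noindent
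\emph{Step 2: The linearized equation.} The error at $y=0$ being flat, we can
linearize the equivalent form \eqref{AVa} at fixed area, at the cost of flat
terms. For $h\le3$ the variation of the geometry plays no role, since $f_0=0$.
Elsewhere the variations of $h$, $f$ and $M$ at fixed area are $\av\varphi_0$,
$v=\mathsf Ky$ and $\int_{\{\psi_0>h\}}v(\psi_0)$. Up to a flat operator,
$\partial_\tau-\partial_y\cF(\tau,0)$ is thus conjugate by $\mathsf K$ to the
left-hand side of
\begin{equation}\label{eqv}
  \partial_\tau^av-\frac1{T_0}\bigl(M_0v'+\cC v\bigr)'=g\,, \qquad
  \cC v=f_0'\Bigl(\int_{\{\psi_0>h\}}v(\psi_0)\dd x-M_0\av\varphi_0'\Bigr)\,.
\end{equation}
By \eqref{linest}, and since $\int(f_0')^2a_0M_0^{-1}\dd h\lesssim1/\tau$, we have
$\int(\cC v)^2M_0^{-1}\dd h\lesssim\tau^{-1}\|v\|_{X_0}^2$. Multiplying \eqref{eqv}
by $vT_0$, we find
\begin{equation}\label{env}
  \frac{\rm d}{{\rm d}\tau}\|v\|_{X_0}^2+\int M_0(v')^2\dd h \,\le\,
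  \frac C\tau\,\|v\|_{X_0}^2+\tau\|g\|_{X_0}^2\,.
\end{equation}

Let $|g|_N$ be the sum of the norms of $\tau^{-N}\partial_\tau^jg$ in
$L^2(0,\tau_0;X_0)$ for $j\le4$. Let $\|y\|_N$ be the same sum with $X_1$ in place
of $X_0$, plus $|\dot y|_N$. The principal part of \eqref{eqv} is self-adjoint
with domain $X_1$. The other terms are tame operators from its form domain to
$X_0$. If $g$ vanishes near $\tau=0$, there is therefore a solution with the same
property. By \eqref{env}, the $L^2X_0$ norm of $\tau^{-N}v$ is bounded by that of
$\tau^{-N}g$ for $N$ large. Testing with $\dot v$ bounds $\dot v$ in $X_0$ and $v$
in $X_1$, with the loss of a fixed power of $\tau$. Each time derivative of $v$
solves \eqref{eqv} with a source controlled by the previous ones. Hence there is
$N_0$, independent of $N$, such that
\[
  \|\mathsf K^{-1}v\|_{N-N_0} \,\le\, C_N\,|\mathsf K^{-1}g|_N \qquad
  \text{for all large }N\,.
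\]
By density the restriction on the support of $g$ can be removed.

\smallskip\noindent
\emph{Step 3: The fixed point.} What remains of $\cF$ is a sum $\mathcal Q(y)$ of a
flat affine map and a tame analytic map vanishing to second order. As $H^4$ is an
algebra, there is $N_1$ such that $\mathcal Q$ is bounded and Lipschitz from the
unit ball of $\|\cdot\|_N$ to the norm $|\cdot|_{2N-N_1}$, for all large $N$. Fix a
large $N>N_0+N_1$. The solution operator composed with $\mathcal Q$ then gains the
factor $\tau_0^{N-N_0-N_1}$, and is a contraction for $\tau_0$ small. The fixed
point satisfies $\|y\|_{2N-N_0-N_1}<\infty$, and by iteration all the norms
$\|y\|_{N'}$ are finite.
\end{proof}

\begin{corollary}\label{correg}
The difference $\bp-\psi_0$ is $\cO(\tau^\infty)$ in $B$, together with its
derivatives of order at most two in $(x,\tau)$, and so are $V-V_0$ and its
derivative. On $\{\psi_0\ge1/2\}$ the same holds for
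$\nabla^j\partial_\tau^l(\bp-\psi_0)$ with $l\le1$ and any $j$. On $[0,m-1]$ it
holds for $\partial_h^j\partial_\tau^l(f-f_0)$ with $j\le1$ and $l\le2$. For $h>0$
the latter derivatives exist for all $j$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma~\ref{lemwave} and the chain rule. For
$h\le1$ we have $f=y$, and $X_1$ controls the $C^1$ norm there. On
$\{\bp\ge h_0\}$, for any $h_0>0$, all spatial derivatives of $\bp$ and $f$ are
polynomially bounded by Lemma~\ref{lemint}. We interpolate between these bounds and
the bounds on two time derivatives of $\bp-\psi_0$, or on three of $y$.
\end{proof}

This proves Theorem~\ref{thmA}, except for the positivity of $f'$, which is
established in Section~\ref{ssec35}. From now on $x_c$ denotes the maximum point
of $\bp$, and \eqref{scale} holds for $\bp$.

\subsection{The coefficients of the averaged equation}\label{ssec34}

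We separate the core from the tail at the level $h_1$ defined by
\[
  \e^{-4\pi h_1} \,=\, 400\,\tau\,\lt\,.
\]
Then $|\xi|^2\ge500\,\lt$ where $\bp\le h_1$, and $|\xi|^2\lesssim\lt$ where
$\bp\ge h_1-1$. We write
\[
  \gamma=\beta/k\,, \qquad \gamma_0=\gamma(0+)\,, \qquad \tilde\beta=\beta-\gamma_0k\,,
\]
and we set $k(0)=\beta(0)=0$.

\begin{lemma}\label{lemcoef}
There is a constant $L$ such that $k$ is increasing on $[0,m-L]$. Moreover:
\begin{itemize}
\item[i)] on $(0,1]$, $\ k\approx1/\log(2/h)$ and $|k'|\lesssim k^2/h$;
\item[ii)] on $[1,m]$, $\ k+|k'|\lesssim\e^{4\pi h}\lesssim1/\tau$, and
$k\approx\e^{4\pi h}$ on $[1,m-L]$;
\item[iii)] on $(0,h_1]$, $\ |\gamma|\lesssim\tau$ and
$|k\gamma'|+|\gamma_\tau|+|k_\tau/k|\lesssim1$;
\item[iv)] on $(0,m]$, $\ |\tilde\beta|\lesssim\min(h,1)$ and $|\tilde\beta'|\lesssim1$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\psi_P$ is a Green function, the area formula for the Riemann map gives its
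period in the form $T_P=\sum_{n\ge1}c_n\e^{-4\pi nh}$ with $c_n\ge0$. So $T_P$ is
convex and $T_P'\le-4\pi T_P$. Because of the saddles, $T_P=c\log(1/h)+\cO(1)$ as
$h\to0$. By convexity, $-T_P'\approx1/h$ on $(0,1]$.

Consider first $h\le1$. Apply Lemma~\ref{lemdiv} to $-\partial_\tau\psi_0$, cut off
near $x_*$, and compose the flow of the resulting field, started at $\tau=0$, with
$\Xi$. This gives a diffeomorphism $\Xi_P$ with $\bp\circ\Xi_P=\psi_P$ on
$\{0\le\psi_P\le1\}$, and
$\|\partial_\tau^l(\Xi_P-\mathrm{id})\|_{C^1}\lesssim\tau^{2-l}$ for $l\le2$. Hence
\[
  |\partial_\tau^l(a-a_P)|\lesssim\tau^{2-l}\,, \qquad
  |\partial_\tau^l(T-T_P)|\lesssim\tau^{2-l}\,T_P\,.
\]
We also pull back the formula
$T'=\oint\dv\bigl(\nabla\bp/|\nabla\bp|^2\bigr)|\bu|^{-1}\dd s$. Since
$\nabla^2(\bp-\psi_P)=\cO(\tau^2)$, we get
$|T'-T_P'|\lesssim\tau^2\oint|\nabla\psi_P|^{-3}\dd s\lesssim\tau^2/h$. So
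$-T'\approx1/h$. Now $k=M/T$ and $\gamma=(a_\tau+Tf)/M$, where $M-1$, $M_\tau$,
$f'$ and $f_\tau'$ are $\cO(\tau^\infty)$ and $f(0)=0$. All the claims for $h\le1$
follow. For iv) we use $\tilde\beta=k(\gamma-\gamma_0)$ and
$|\gamma-\gamma_0|\lesssim h/k$.

For $h\ge1$ we work at the scale $\varrho\approx\e^{-2\pi h}$. As
$b=(\partial_\tau-\Delta)\bp$, estimate \eqref{symb} gives
$|\nabla^jb|\lesssim\tau\varrho^{-2-j}$ and $|\partial_\tau b|\lesssim\varrho^{-2}$.
Thus $|\beta|+|\beta'|\lesssim\tau\varrho^{-2}$, and likewise
$k+|k'|\lesssim\varrho^{-2}$. If $h\le m-L$ with $L$ large, $\bp-\psi_P$ is small in
$C^2$ at the scale $\varrho$. Then $k\approx1/T_P$, and $k'/k$ is close to
$-T_P'/T_P\ge4\pi$. If $h\le h_1$, we have in addition
$|\nabla^j\partial_\tau\bp|\lesssim\varrho^{-j}$. This gives $|k_\tau|\lesssim k$ and
$|\beta_\tau|\lesssim\varrho^{-2}$, and the remaining claims follow.
\end{proof}

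\subsection{The functional relationship}\label{ssec35}

In the tail, $f$ is smaller than the error in Corollary~\ref{correg}. Its sign and
its relative variations must therefore be recovered from the equation.

\begin{proposition}\label{propf}
The function $f$ extends to $[0,\infty)$ in such a way that $f'(0)>0$ and
\begin{equation}\label{mono}
  f'(h)\,\lesssim\, f'(\tilde h)\,\lesssim\,1/\tau \qquad\text{for }\,0\le h\le\tilde h\,.
\end{equation}
For $h\ge m-L-1$ we have $f'\approx1/\tau$ and $|f''|+|f'''|+\tau|f_\tau'|\lesssim1/\tau$.
For $h_1-1\le h\le m$,
\begin{equation}\label{core}
  \frac{f'}{f}\approx\frac{f''}{f'}\approx\frac{\varrho^2}{\tau}\,, \qquad
  |f'''|\lesssim\lt^2f'\,, \qquad |f_\tau|\lesssim\frac{f'}{\tau}\,, \qquad
  \tau f'(\bp)\,W_0(\xi)=1+o(1)\,.
\end{equation}
For $0<h\le h_1$,
\begin{gather}
  f_\tau \,\ge\, -C\min(h,1)\,f'\,, \label{AB}\\
  f'+|f''|+|f_\tau|+|f_\tau'| \,\le\, \tau^{20}\sqrt{f'}\,, \qquad
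  |f'''| \,\le\, \tau^{20}\bigl(1+|\log h|\bigr)\sqrt{f'}\,. \label{tail}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: The core.} Where $|\xi|^2\lesssim\lt$, the functions
$\log(\tau\bo)-\log G$ and $\bp-m-\cN G+\cN G(0)$ are $\cO(\tau^{3/4})$ with all
their $\xi$-derivatives. Hence $\log(\tau f(m+s))=\log f_G(s)+\cO(\tau^{1/2})$ in
$C^3$. The formula $f_G'=1/W_0$ and equation \eqref{AVh} then give \eqref{core}.
They also give $f_\tau(h_1)>0$. We extend $f_G$ with positive slope, affinely for
$s\ge1$. We extend $\tau f(m+s)-f_G(s)$ by a fixed linear extension operator, with
support in $s\le1$. As $|\dot m|\lesssim1/\tau$, the bounds for $h\ge m-L-1$ follow.

\smallskip\noindent
\emph{Step 2: Positivity.} Since
$|\nabla^j\partial_\tau^l\omega_0|\lesssim\tau^{-1-l-j/2}\e^{-|\xi|^2/5}$,
Corollary~\ref{correg} implies
\begin{equation}\label{abs}
  |f'|+\tau|f'_\tau|+\tau^2|f'_{\tau\tau}| \,\lesssim\, \tau^{48} \qquad
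  \text{on }\,[0,h_1(\tau)]\times[\tau/2,2\tau]\,.
\end{equation}
We use the maximum principle in the region $\{0<h<h_1(\tau)\}$. All functions to
which we apply it tend to zero uniformly as $\tau\to0$. First, $\cL f=0$ gives
$f>0$. For fixed $\tau_*>0$, the function $h+h^{3/2}-(\tau_*-\tau)$ is a subsolution
on $[0,s]\times[\tau_*-2s,\tau_*]$ when $s$ is small. Comparing a small multiple of
it with $f$, we get $f'(0,\tau_*)>0$. Next, $\e^{-\gamma_0h}f'$ solves a parabolic
equation with zeroth order coefficient
$\dot\gamma_0h+\tilde\beta'+\gamma_0\tilde\beta=\cO(\lt)$, and is positive on both
lateral boundaries. Hence $f'>0$.

\smallskip\noindent
\emph{Step 3: A lower bound on $f_\tau$}, in the spirit of \cite{AB}.
Differentiating \eqref{AVh}, we find
\[
  \cL f_\tau=\frac{k_\tau}{k}\,f_\tau-k\gamma_\tau f'\,, \qquad
  \cL f'=\frac{k'}{k}\,f_\tau-k\gamma'f'\,.
\]
For any $\lambda(h,\tau)$, the function $Q=f_\tau+\lambda f'$ thus satisfies
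$\cL Q=c_1Q+c_2f'$, with
\[
  c_1=\frac{k_\tau}{k}+\lambda\frac{k'}{k}-2\lambda'\,, \qquad
  c_2=\lambda_\tau-k\lambda''-\beta\lambda'-k\gamma_\tau-\lambda k\gamma'-c_1\lambda\,.
\]
We take $\lambda=\Lambda_0(1-\e^{-h})+\Lambda_1\tau(\e^{4\pi h}-1)$ with
$\Lambda_0,\Lambda_1\ge1$. Since $\tau\e^{4\pi h}\le1/\lt$, for small $\tau$ we have
$\lambda\le2\Lambda_0\min(h,1)$ and $|\lambda'|\le2\Lambda_0$. By
Lemma~\ref{lemcoef}, $|c_1|\le C\Lambda_0$ and
\[
  c_2 \,\ge\, \Lambda_1(\e^{4\pi h}-1)+\Lambda_0k\,\e^{-h}-Ck-C\Lambda_0^2\min(h,1)\,,
\]
with $C$ independent of $\Lambda_0$ and $\Lambda_1$. We choose $\Lambda_0$ to absorb
$Ck$ for $h\le1$, and then $\Lambda_1$ to absorb the rest. Thus $c_2\ge0$. As $Q=0$
at $h=0$ and $Q>0$ at $h=h_1$, we obtain $Q\ge0$, which is \eqref{AB}. It follows
that $f''/f'\ge-\lambda/k-|\gamma|$. This lower bound has a bounded integral over
$(0,h_1)$, and \eqref{mono} is proved.

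\smallskip\noindent
\emph{Step 4: Relative bounds.} A nonnegative function $g$ on $[\tau/2,2\tau]$
satisfies Glaeser's inequality \cite{Gl}
\[
  \tau^2\dot g(\tau)^2 \,\lesssim\, g(\tau)\,\sup\bigl(g+\tau^2|\ddot g|\bigr)\,.
\]
With $g=f'(h,\cdot)$ and \eqref{abs}, this gives
$|f'_\tau|\lesssim\tau^{23}\sqrt{f'}$. By \eqref{mono},
$|f_\tau|\lesssim\tau^{23}h\sqrt{f'}$. The other bounds in \eqref{tail} follow from
$f''=f_\tau/k+\gamma f'$, from its derivative, and from Lemma~\ref{lemcoef}.
\end{proof}

\section{Correction to the limiting solution}\label{sec4}

We turn to the proof of Theorem~\ref{thmB}. Let $\tau_1=\delta^\kappa$, where
$\kappa\le1/50$ will be fixed at the end. All constants below are independent of
$\delta$ and $\kappa$, and $\delta$ is small depending on $\kappa$. We write
\[
  w=\omega-\bo\,, \qquad \phi=\psi-\bp=\cG w-(U-V)x_2\,, \qquad \tilde u=u-\bu\,.
\]
By Theorem~\ref{thmDG2}\,ii) with $n$ large and Corollary~\ref{correg},
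\begin{equation}\label{init}
  \|(1+|x|)w\|_1+\|w\|_2+|U-V| \,\le\, \delta^{3/4}\,, \qquad 0<\tau\le\tau_1\,.
\end{equation}
It remains to treat the interval $[\tau_1,\tau_0]$. There we can afford errors of
size $\tau_1^{-C}\delta^c$ and a growth rate $C/\tau$, since both cost only a factor
$\delta^{-C\kappa}$. This is why it matters that $\kappa$ is arbitrary in \cite{DG}.

\subsection{The energy functional}\label{ssec41}

The ratio $\omega/\bo$ is not controlled in the tail, so we do not linearize.
Instead we compare the two vorticities through the labels
\[
  \sigma \,=\, f^{-1}(\omega)\,\ge\,0\,, \qquad p \,=\, f^{-1}(\bo)\,=\,\max(\bp,0)\,.
\]
Here $f$ is restricted to $[0,\infty)$, and its derivatives at $0$ are one-sided.
By \eqref{apriori}, $\sigma\le m+C$. Let $\Phi(\omega)=\int_0^\omega f^{-1}$ and
\[
  D \,=\, \int\bigl(\Phi(\omega)-\Phi(\bo)\bigr)-E[\omega]+E[\bo]\,.
\]
Since $I[w]=0$, we have $D=D_0-E[w]$, where
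\begin{equation}\label{D0}
  D_0=\int\!\!\int_p^\sigma f'(h)(h-\bp)\dd h\dd x=\int_0^\infty f'(h)\,\mathsf d(h)\dd h\,,
  \qquad \mathsf d(h)=\int_{E_h}|h-\bp|\dd x\,,
\end{equation}
and $E_h$ is the symmetric difference of $\{\sigma>h\}$ and $\{\bp>h\}$. The density
of $D_0$ dominates $\mathsf b=\int_p^\sigma f'(h)(h-p)\dd h\ge0$. We also monitor
the excess mass of the core,
\[
  \mu=\int\!\!\int_p^\sigma\theta(h)f'(h)\dd h\dd x\,, \qquad
  \theta(h)=\vartheta\bigl(4(h-h_1)+5\bigr)\,.
\]

Fix $\mathsf g\in C_c^\infty(B)$, odd in $x_1$ and equal to $x_1$ near $x_*$. For
$\tau\ge\tau_1$ we define the frame by keeping $\int\mathsf g\omega$ constant, so
that $|\int\mathsf gw|\lesssim\delta^{3/4}$. This is possible as long as
$\int\omega\,\partial_1\mathsf g\ge1/2$. By \eqref{init}, $D_0+|\mu|\le\delta^{1/2}$
at time $\tau_1$. We work on the maximal interval $[\tau_1,\tau_2]\subset
[\tau_1,\tau_0]$ on which
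\begin{equation}\label{boot}
  D_0+\mu^2 \,\le\, \tau_1^{50}\,.
\end{equation}
This interval is nontrivial for small $\kappa$, and \eqref{el1} below shows that the
frame can be continued throughout it.

\begin{lemma}\label{lemel}
Let $\eps^2=\tau^{-1}(D_0+\delta)\log(1/\delta)$. Then
\begin{gather}
  \tau\|w\|_2^2+f'(0)\|\sigma-p\|_2^2+\int_{\Pi\setminus B_0}x_2\,\omega
  \,\lesssim\, D_0\,, \label{el1}\\
  \int_0^{h_1}\bigl(1+|\log h|\bigr)\sqrt{f'}\,|E_h\cap B|\dd h+
  \int_{h_1}^\infty f'\,|E_h|\dd h \,\lesssim\, \lt\sqrt{D_0}\,, \label{el2}\\
  \|\tilde u\|_\infty+|U-V| \,\lesssim\, \eps\,. \label{el3}
\end{gather}
\end{lemma}

\begin{proof}
Estimate \eqref{el1} follows from \eqref{mono}, from $w^2\le2\mathsf b\sup f'$, and
from $-\bp\gtrsim x_2$ outside $B_0$.

For any $s>0$, the part of $E_h$ where $|\bp-h|\ge s$ has measure at most
$\mathsf d(h)/s$. The set $\{|\bp-h|<s\}\cap B$ has measure $\cO(s(1+|\log h|))$. If
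$h\ge h_1$ and $s\le1$, its measure is $\cO(s\tau\lt)$, and it is empty when
$h\ge m+1$. Optimizing in $s$, we get
\[
  |E_h\cap B|\lesssim(1+|\log h|)\sqrt{\mathsf d(h)}\,, \qquad
  |E_h|\lesssim\1_{\{h\le m+1\}}\sqrt{\tau\lt\,\mathsf d(h)}+\mathsf d(h)
  \quad\text{for }h\ge h_1\,.
\]
Now \eqref{el2} follows from the Cauchy-Schwarz inequality and $f(m+1)\lesssim1/\tau$.

Splitting the Biot-Savart integral at distances $\delta$ and $1/\delta$, we find
\[
  \|\nabla\cG w\|_\infty\lesssim\delta\|w\|_\infty+\|w\|_2\sqrt{\log(1/\delta)}
  +\delta\|w\|_1\lesssim\eps\,.
\]
Our choice of frame gives $\int\omega\,u\cdot\nabla\mathsf g=\cO(\delta)$, whereas
$\int\bo\,\bu\cdot\nabla\mathsf g=0$. Subtracting, we obtain
$|U-V|\lesssim\|\nabla\cG w\|_\infty+\|w\|_2\|\bu\|_{L^2(B)}+\delta$. As
$\|\bu\|_{L^2(B)}^2\lesssim\lt$, this proves \eqref{el3}.
\end{proof}

\begin{proposition}\label{propcoer}
We have $\,D_0+\tau^{-2}\mu^2\lesssim D+\tau^{-2}\mu^2+\delta$.
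\end{proposition}

\begin{proof}
Let $w_1$ be the restriction of $w$ to the set where $\bp>h_1-1/2$ and
$|\sigma-\bp|\le\tau$, and let $w_2=w-w_1$. Recall that $w=\int_p^\sigma f'$. If
$\bp>h_1-1/2$ and $|\sigma-\bp|>\tau$, then $|w|\lesssim\mathsf b/\tau$, because $f'$
is almost constant on $[p-\tau,p+\tau]$ by \eqref{core}. If $\bp\le h_1-1/2$, the
levels $h>h_1$ contribute at most $2\mathsf b$ to $|w|$. In $B$, the levels
$h\le h_1$ are handled by \eqref{tail} and \eqref{el2}. With \eqref{el1} and
\eqref{boot}, we obtain
\[
  \|w_2\|_{L^1(B)}+\|x_2w_2\|_1+\Bigl|\mu-\int w_1\Bigr| \,\lesssim\, \tau^{19}\sqrt{D_0}\,.
\]
By \eqref{Ebound}, $E[w_2]\lesssim\tau^{18}D_0$.

Let $\Omega(\xi)=\tau w_1(x)$. By \eqref{core}, $\frac12\int W_0\Omega^2\le(1+o(1))D_0$.
The conditions $I[w]=0$ and $|\int\mathsf gw|\lesssim\delta^{3/4}$ give
\[
  \Bigl|\int\Omega\Bigr|+\sqrt\tau\,\Bigl|\int\xi\,\Omega\Bigr| \,\lesssim\,
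  |\mu|+\tau^{19}\sqrt{D_0}+\delta^{3/4}\,.
\]
Expanding the Green function of $\Pi$, we have
\[
  E[w_1]=\frac12\int\Omega\,\cN\Omega+\frac1{4\pi}\log\frac{2}{\sqrt\tau}\,
  \Bigl(\int\Omega\Bigr)^2+\cO(\sqrt\tau)\int W_0\Omega^2\,.
\]
Since $\sqrt E$ is a norm, Lemma~\ref{lemGS} yields
$E[w]\le(1-\kappa_0/2)D_0+C\mu^2/\tau+\delta$.
\end{proof}

\subsection{The effect of fast advection}\label{ssec42}

The large factor in \eqref{NS} is used in two ways. It flushes out the vorticity
that leaves the dipole, and it forces $u\cdot\nabla\omega$ to be small on average.

We call a function $\chi(x,\tau)$ supported in $\bar B$ \emph{admissible} if, for
each $\lambda\in(0,1/2)$, it lies within $C\lambda$ in $L^2_{x,\tau}$ of a compactly
supported function that vanishes near $\partial\Pi$ and has Lipschitz norm at most
$(\lambda\tau_1)^{-C}$ in $(x,\tau)$.

\begin{lemma}\label{lemfast}
We have
\begin{equation}\label{wake}
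  \int_{\tau_1}^{\tau_2}\!\!\int_{B\setminus B_0}\omega^2 \,\lesssim\, \delta/\tau_1\,.
\end{equation}
Let $\chi$ be admissible. Let $g(\omega,\tau)$ have $C^{2/3}$ norm at most
$\mathsf M$, and assume that $\|\nabla[g(\omega,\tau)]\|_{L^2_{x,\tau}}\le\mathsf M$.
Then, for some $c_0\in(0,1/4]$ independent of $g$, and all $\tau\in[\tau_1,\tau_2]$,
\begin{equation}\label{fast}
  \Bigl|\int_{\tau_1}^\tau\!\int\chi\;u\cdot\nabla\bigl[g(\omega,\cdot)\bigr]\Bigr|
  \,\lesssim\, \mathsf M\,\tau_1^{-C}\delta^{c_0}\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $e=(1,\pm1)$. By \eqref{el3}, $u\cdot e\le-1/20$ for $|x|\ge R$. Take a smooth
bounded nondecreasing function $j$, with $j'(s)=0$ for $|s|\le2R$ and $j'(s)=1$ for
$3R\le|s|\le6R$. Then
\[
  \frac{\rm d}{{\rm d}\tau}\int j(x\cdot e)\,\omega^2=\frac1\delta\int j'(x\cdot e)\,
  (u\cdot e)\,\omega^2+2\int j(x\cdot e)\,\omega\Delta\omega\,.
\]
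Integrating in time and using \eqref{apriori} for both signs, we get \eqref{wake}.

In \eqref{fast}, replacing $\chi$ by its approximation costs
$\mathsf M\lambda\tau_1^{-C}$. After an integration by parts, replacing $g$ by its
mollification $g_s$ at scale $s$ costs $\mathsf Ms^{2/3}(\lambda\tau_1)^{-C}$. By
\eqref{NS},
\[
  u\cdot\nabla[g_s(\omega)] \,=\, \delta\,\partial_\omega g_s(\omega)\,
  (\Delta\omega-\partial_\tau\omega)\,.
\]
Integrating by parts in $x$ and $\tau$ and using \eqref{apriori}, we bound the
remaining integral by $\mathsf M\delta s^{-2}(\lambda\tau_1)^{-C}$. We choose
$s=\delta^{1/4}$, and take for $\lambda$ a small power of $\delta$.
\end{proof}

We now construct the test functions. Every stream line in $\Pi\setminus\{x_c\}$
crosses the half-line $\Sigma$ that goes vertically upward from $x_c$. Let
$\mathsf t(x)$ be the signed travel time from $\Sigma$ to $x$, with
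$|\mathsf t|\le T/2$ in $A$. Let $\mathcal Iq(x)$ be the time integral of $q$ along
this path. We fix a cut-off $0\le\zeta\le1$, equal to one on $B_0$ and supported
in $\bar B$, and we define
\[
  q_1=|\bu|^2-k(p)\,, \qquad q_2=b-\beta(p)\,, \qquad \chi_i=\zeta\,\mathcal Iq_i\,.
\]

\begin{lemma}\label{lemtest}
We have $|\chi_i|\lesssim\zeta\varrho^2$, and $\bu\cdot\nabla\chi_i=q_i$ in $B_0$.
There is a Lipschitz function $\Theta$ on $B$ with $|\nabla\Theta|\lesssim|\bu|$ and
\begin{equation}\label{Theta}
  \nabla\Theta=\bu \quad\text{outside }A\,, \qquad
  \bu\cdot\nabla\Theta\le|\bu|^2 \quad\text{in }A\,.
\end{equation}
The functions $\chi_1$, $\chi_2$ and $\zeta\Theta$ are admissible.
\end{lemma}

\begin{proof}
The $q_i$ have zero averages in $A$, so $\mathcal Iq_i$ is continuous there. On
$\{\bp\ge1\}$ we have $q_2=\cO(1)$. The comparison with a radial flow made after
\eqref{symb} shows that $|\bu|^2$ is a function of $\bp$ up to $\cO(1)$, so
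$q_1=\cO(1)$ as well. As $T\approx\varrho^2$, the bound on $\chi_i$ holds in this
region. In the rest of $B$ the stream lines have bounded length, and
$|\bu|^2+|b|\lesssim|\bu|$ because $b$ vanishes on the axis. So $\mathcal Iq_i$ is
bounded there.

Let $\Theta_0=\mathcal I(|\bu|^2)$, the circulation along the stream line from
$\Sigma$. It is well defined off the segment joining $x_c$ to the origin. As $\bu$
is orthogonal to $\Sigma$, Stokes' formula shows that
$\nabla\Theta_0-\bu=\pm\,\mathsf t\,\bo\,\nabla\bp$, and
$|\mathsf t\bo|\le Tf\lesssim1$. Let $\alpha$ be the polar angle about $x_c$,
measured from that segment. In a thin fixed sector $\{|\alpha|<\alpha_0\}\cap\Pi$,
which lies in $A$, the fluid turns counterclockwise. We set
\[
  \Theta=\eta\,\Theta_0\,, \qquad \eta=\min(1,|\alpha|/\alpha_0)\,.
\]
For $x_1<0$ we have $\Theta_0>0$ and $\eta$ is nonincreasing along the flow. For
$x_1>0$ both signs are reversed. Thus $\Theta_0\,\bu\cdot\nabla\eta\le0$, which gives
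\eqref{Theta}. In the sector, $|\Theta_0\nabla\eta|\lesssim M(\bp)/|x-x_c|\lesssim|\bu|$.

To prove admissibility, we cut off the sets $\{|\bp|\lesssim\lambda^3\}$ and
$\{|x-x_c|\lesssim\lambda\}$, whose measure in $B$ is $\cO(\lambda^2)$. On the
remaining paths $|\bu|\ge\lambda^C$, and the time integral of $|\nabla\bu|$ is
$\cO(\log(1/\lambda))$ by \eqref{scale}. The functions $\bu$ and $b$ are Lipschitz in
$(x,\tau)$ with constant $\tau^{-C}$. Gr\"onwall's lemma then bounds the derivatives
of the flow, of $\mathsf t$ and of our three functions by $(\lambda\tau_1)^{-C}$.
\end{proof}

The $\chi_i$ may jump across $\partial A$. Integrations by parts along $\bu$ are
nevertheless legitimate and produce no boundary terms, as one sees by inserting a
cut-off that depends only on $\bp$.

\subsection{The energy identity}\label{ssec43}

Let $\ell_0=\delta^{c_0/2}$. For $\ell\in[\ell_0,2\ell_0]$ we set
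\[
  S=\{\sigma>\ell\}\,, \qquad \sigma_\ell=\max(\sigma,\ell)\,, \qquad
  K=\int f'(\sigma)\,\bigl|\nabla\sigma-\1_S\,\zeta\,\nabla\bp\bigr|^2\,.
\]
The set $S$ plays the role of the support of $\omega$. The dissipation $K$ is
designed to be insensitive to a displacement of the corner of $\bo$.

\begin{definition}
A function of $(\tau,\ell)$ is \emph{negligible} if its mean in $\ell$ has an
integral over $[\tau_1,\tau]$ that is $\cO(\tau_1^{-C}\delta^c)$, uniformly for
$\tau\le\tau_2$, with $c>0$. We write $\simeq$ and $\preceq$ for equality and
inequality up to negligible terms.
\end{definition}

Put $\cD=\int f'(\sigma)|\nabla\sigma|^2$. As
$\partial_\tau\Phi(\omega)=-\int_0^\sigma f_\tau\dd h$ at fixed $\omega$, we have
\begin{equation}\label{dPhi}
  \frac{\rm d}{{\rm d}\tau}\int\Phi(\omega) \,=\, -\cD-\int\!\!\int_0^\sigma f_\tau\dd h\dd x\,.
\end{equation}
By Proposition~\ref{propf}, $-f_\tau\lesssim f'/\tau$ on the range of $\sigma$. Hence
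$\int_{\tau_1}^{\tau_0}\cD\le\tau_1^{-C}$. The same proposition gives
$|f''|+|f_\tau|\le\tau^{-C}\sqrt{f'}$ on that range. It follows that
$f'(\sigma)^{3/2}$ is a Lipschitz function of $(\omega,\tau)$ with constant
$\tau_1^{-C}$, and that $\|\nabla f'(\sigma)\|_2^2\le\tau^{-C}\cD$. By \eqref{mono}, the
mean in $\ell$ of $f'(0)\1_S$ is Lipschitz in $(\omega,\tau)$ with constant
$C/\ell_0$. So \eqref{fast} implies
\begin{equation}\label{inv}
  \int\chi_i\,u\cdot\nabla g_i(\sigma_\ell)\simeq0\,, \qquad
  f'(0)\int_Su\cdot\nabla(\zeta\Theta)\simeq0\,, \qquad\text{where }\,g_1=f',\ g_2=f\,.
\end{equation}
Moreover $f'(0)\1_S\lesssim\omega/\ell$ and
$|f'(\sigma)-f'(0)|\le\tau^{-C}\omega^{2/3}$. So \eqref{wake} implies
\begin{equation}\label{ann}
  \int_{B\setminus B_0}\Bigl(\omega+|f'(\sigma)-f'(0)|+f'(\sigma)\1_S\Bigr)\simeq0\,.
\end{equation}
In particular
\begin{equation}\label{K0}
  K_0\,:=\,\int_{S\cap B}f'(\sigma)\,|\nabla(\sigma-\bp)|^2 \,\preceq\, 2K\,.
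\end{equation}

\begin{lemma}\label{lemid}
We have
\[
  \dot D+K \,\simeq\, \|w\|_2^2-\int_{\Pi\setminus B_0}b\,\omega
  +\mathrm{R}_{\rm av}+\mathrm R_{\rm sep}+\mathrm R_1-\mathrm R_2\,,
\]
where the averaged term, the separatrix term and the oscillating terms are
\begin{align*}
  \mathrm R_{\rm av}&=\int\!\!\int_p^\sigma\mathsf r(p,h)\dd h\dd x\,, \qquad
  \mathsf r(p,h)=k(p)f''(h)-\beta(p)f'(h)-f_\tau(h)\,,\\
  \mathrm R_{\rm sep}&=f'(0)\Bigl(\int_{B_0}(\1_S-\1_A)|\bu|^2-
  \int_{\partial A}\phi\,|\bu|\dd s\Bigr)\,,\\
  \mathrm R_i&=\int_{B_0}q_i\,\bigl(g_i(\sigma)-g_i(p)\bigr)-\int_Aq_i\,g_i'(p)\,\phi\,.
\end{align*}
\end{lemma}

\begin{proof}
Since $\partial_\tau\bo$ is supported in $\bar A$ and has zero impulse,
$\int(p-\cG\bo)\partial_\tau\bo=0$. With \eqref{apriori} and \eqref{dPhi}, this gives
\[
  \dot D \,=\, -\cD+\|\omega\|_2^2-\int\!\!\int_p^\sigma f_\tau\dd h\dd x\,.
\]
We expand the square in $K$. The cross term is
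\[
  \int_S\zeta\,\nabla\omega\cdot\nabla\bp=\int\bigl(\omega-f(\ell)\bigr)_+
  \bigl(\bo-\nabla\zeta\cdot\nabla\bp\bigr)\simeq\int\omega\,\bo\,.
\]
As $\|\bo\|_2^2=\int_Af'(p)|\bu|^2$, we deduce with \eqref{ann} that
\begin{equation}\label{id1}
  \dot D+K\simeq\|w\|_2^2+\int_{B_0}\Bigl(f'(0)(\1_S-\1_A)+f'(\sigma)-f'(p)\Bigr)|\bu|^2
  -\int\!\!\int_p^\sigma f_\tau\dd h\dd x\,.
\end{equation}

Both $w$ and $\partial_\tau\bo$ have zero impulse, so
$\int w\,\partial_\tau\bp=\int\phi\,\partial_\tau\bo$. Integrating by parts in $A$,
where $\partial_n\bo=-f'(0)|\bu|$ on the boundary, we find
\[
  \int w\,\bo=-\int_A\phi\,\Delta\bo-f'(0)\int_{\partial A}\phi\,|\bu|\dd s\,.
\]
By \eqref{AVh}, $\Delta\bo-\partial_\tau\bo=q_1f''(p)-q_2f'(p)$ in $A$. Therefore
\[
  0=-\int b\,w-\int_A\bigl(q_1f''(p)-q_2f'(p)\bigr)\phi-f'(0)\int_{\partial A}\phi\,|\bu|\dd s\,.
\]
We add this to \eqref{id1} and substitute $|\bu|^2=k(p)+q_1$ and $b=\beta(p)+q_2$.
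\end{proof}

Outside $B_0$ we have $|b|=|\partial_\tau\bp|\lesssim x_2$. So the first two terms on
the right-hand side are $\cO(D_0/\tau)$ by \eqref{el1}. We estimate the others in turn.

\subsection{The averaged term}

\begin{lemma}\label{lemav}
We have $\,\mathrm R_{\rm av}\le CD_0/\tau$.
\end{lemma}

\begin{proof}
We show that $\int_p^\sigma\mathsf r(p,h)\dd h\le C\mathsf b/\tau$ at every point.
For $h\le m$, equation \eqref{AVh} gives
\[
  \mathsf r(p,h)=\mathsf y(h)\bigl(k(p)-k(h)\bigr)-f'(h)\bigl(\tilde\beta(p)-
  \tilde\beta(h)\bigr)\,, \qquad
  \mathsf y=f''-\gamma_0f'=\frac{f_\tau+\tilde\beta f'}{k}\,.
\]
The second term is harmless, since $\tilde\beta$ is Lipschitz. We distinguish three
ranges.

If $h\ge m-L-1$, then $f'(h)\approx1/\tau$ and
$|\mathsf r|\lesssim\tau^{-2}|h-p|$. For $h\le m$ this follows from
Lemma~\ref{lemcoef}, and for $h>m$ from $|\partial_h\mathsf r|\lesssim\tau^{-2}$.

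Suppose that $p\ge m-L$ and that the interval of integration contains levels
$h\le m-L-1$. Then $\mathsf b\gtrsim1/\tau$, while
$\int_0^m|\mathsf r|\dd h\lesssim\tau^{-1}\int_0^m(f'+|f''|)\dd h\lesssim\tau^{-2}$.

Finally, let $p,h\le m-L$. As $k$ is increasing in this range, the positive part
of $\mathsf y$ gives a nonpositive contribution. By \eqref{core}, \eqref{AB} and
Lemma~\ref{lemcoef}\,iv), the negative part is at most $C\min(h,1)f'/k$. It remains
to observe that
\[
  \frac{\min(h,1)}{k(h)}\,\bigl|k(p)-k(h)\bigr| \,\lesssim\, \frac{|p-h|}{\tau}\,.
\]
If $p\le h/2$, this holds because $|k(p)-k(h)|\le k(h)$. Otherwise it follows from
the bounds on $k'$ in Lemma~\ref{lemcoef}\,i),\,ii).
\end{proof}

\subsection{The separatrix term}

This term is linear in the displacement of $\partial S$, which we measure by
$N=\int\zeta\,|\1_S-\1_A|\,|\bu|$.

\begin{lemma}\label{lemsep}
We have $\sqrt{f'(0)}\,N\lesssim\sqrt{K_0}+\eps+\sqrt\ell$, and
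$\,\mathrm R_{\rm sep}\preceq Cf'(0)\,\eps N$.
\end{lemma}

\begin{proof}
Let $v=|\sigma_\ell-\max(\bp,\ell)|$ and $X=\zeta\nabla\bp/|\nabla\bp|$. On
$S\setminus\{\bp>\ell\}$ we have $\nabla v=\nabla\sigma$. On $\{\bp>\ell\}\setminus S$
we have $\nabla v=\nabla\bp$. Hence
\[
  X\cdot\nabla v \,\ge\, \zeta\,|\bu|\,\1_{E_\ell}-\zeta\,\1_S\,|\nabla(\sigma-\bp)|\,.
\]
The function $v$ vanishes on the axis, so integration gives
\[
  N \,\le\, \int_{S\cap B}|\nabla(\sigma-\bp)|+\int_B|\sigma-p|\,|\dv X|+C\sqrt\ell\,.
\]
We multiply by $\sqrt{f'(0)}$. By \eqref{mono} the first term becomes
$\cO(\sqrt{K_0})$. In the second, $|\dv X|$ is bounded by a multiple of the inverse
distance to the three critical points. Within distance $\delta$ of these points we
use $\sqrt{f'(0)}\,|\sigma-p|\le1$, and elsewhere we use the Cauchy-Schwarz
inequality and \eqref{el1}. This proves the first claim.

The function $\1_S-\1_A$ is nonnegative outside $A$ and nonpositive in $A$. By
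\eqref{Theta},
\[
  (\1_S-\1_A)\,|\bu|^2 \,\le\, (\1_S-\1_A)\,\bu\cdot\nabla\Theta\,.
\]
We integrate, and we use $\int_A\bu\cdot\nabla\Theta=0$, then \eqref{ann} and
\eqref{inv}. We get
\[
  f'(0)\int_{B_0}(\1_S-\1_A)|\bu|^2 \,\preceq\, f'(0)\int_S\bu\cdot\nabla(\zeta\Theta)
  \,\simeq\, -f'(0)\int_S\tilde u\cdot\nabla(\zeta\Theta)\,.
\]
Replacing $S$ by $A$ in the last integral costs $Cf'(0)\eps N$ and a negligible
term. Since $\phi=0$ on the axis and ${\rm d}\Theta=|\bu|\dd s$ on the separatrix,
\[
  -\int_A\tilde u\cdot\nabla\Theta=\int_A{\rm d}\phi\wedge{\rm d}\Theta
  =\int_{\partial A}\phi\,|\bu|\dd s\,.
\]
This cancels exactly the boundary integral in $\mathrm R_{\rm sep}$.
\end{proof}

\subsection{The oscillating terms}

\begin{lemma}\label{lemosc}
For $i=1,2$ we have
\[
  \pm\mathrm R_i \,\preceq\, C\eps\Bigl(\sqrt{\tau K_0}+\tau^{-1/5}\sqrt{D_0}
  +\tau^{20}\sqrt{f'(0)}\,N\Bigr)\,.
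\]
\end{lemma}

\begin{proof}
We drop the index $i$. By \eqref{ann}, Lemma~\ref{lemtest} and \eqref{inv},
\[
  \int_{B_0}q\,\bigl(g(\sigma)-g(p)\bigr)\simeq\int\bigl(g(\sigma_\ell)-g(p)\bigr)\,
  \bu\cdot\nabla\chi=-\int\chi\,\bu\cdot\nabla g(\sigma_\ell)\simeq
  \int\chi\,\tilde u\cdot\nabla g(\sigma_\ell)\,.
\]
As $\bu\cdot\nabla\phi=-\tilde u\cdot\nabla\bp$, we also have
$\int_Aq\,g'(p)\phi=\int\chi\,\tilde u\cdot\nabla g(p)$. Thus
\[
  \mathrm R\,\simeq\,\int\chi\,\tilde u\cdot\Bigl(\1_S\,g'(\sigma)\nabla(\sigma-\bp)
  +\bigl(\1_Sg'(\sigma)-\1_Ag'(p)\bigr)\nabla\bp\Bigr)\,.
\]

By Proposition~\ref{propf}, $g'(\sigma)^2/f'(\sigma)\lesssim\tau^{40}+\lt^3\omega$.
Also $\int_B\varrho^4\omega\lesssim\tau^2+\|w\|_2\lesssim\tau^2$. By the
Cauchy-Schwarz inequality, the first term is $\cO(\eps\sqrt{\tau K_0})$.

In the second term, $|\chi||\nabla\bp|\lesssim\zeta\min(1,|\bu|)$ and
\[
  \bigl|\1_Sg'(\sigma)-\1_Ag'(p)\bigr| \,\le\, \Bigl|\int_p^\sigma|g''|\dd h\Bigr|
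  +|g'(0)|\,|\1_S-\1_A|+C\sqrt\ell\,.
\]
The integral over $B$ of the first summand is
$\int|g''|\,|E_h\cap B|\dd h\lesssim\lt^3\sqrt{D_0}$, by Proposition~\ref{propf} and
\eqref{el2}. Finally $|g'(0)|\le\tau^{20}\sqrt{f'(0)}$ by \eqref{tail}.
\end{proof}

\subsection{Conclusion of the proof}

It remains to control the mass. Let $j=\theta'f'$. This function is supported in
$[h_1-1,h_1]$, where both \eqref{core} and \eqref{tail} hold. Using \eqref{NS} for
$\omega$ and \eqref{AV} for $\bo$, we find
\[
  \dot\mu=-\int\Bigl(j(\sigma)|\nabla\sigma|^2-j(p)|\bu|^2\Bigr)
  +\int\!\!\int_p^\sigma\bigl(\theta_\tau f'-\theta'f_\tau\bigr)\dd h\dd x\,.
\]
In the first integral we write $\nabla\sigma=\zeta\nabla\bp+(\nabla\sigma-\zeta\nabla\bp)$
and use $|j'|\lesssim\lt f'$. In the second the integrand is $\cO(f'/\tau)$, and
$|E_h\setminus B|\le\mathsf d(h)$. By \eqref{tail}, \eqref{el2} and \eqref{boot},
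\[
  |\dot\mu|\lesssim K+\tau^{18}\bigl(\sqrt K+\sqrt{D_0}\bigr)\,, \qquad\text{hence}\qquad
  \frac{\rm d}{{\rm d}\tau}\bigl(\tau^{-2}\mu^2\bigr)\le\frac K4+D_0+\mu^2\,.
\]

We add this to Lemma~\ref{lemid}, and we apply Lemmas~\ref{lemav}--\ref{lemosc},
estimate \eqref{K0} and Young's inequality. All terms involving $K$ are absorbed.
With $\mathcal E=D_0+\tau^{-2}\mu^2$, we are left with
\[
  \frac{\rm d}{{\rm d}\tau}\bigl(D+\tau^{-2}\mu^2\bigr) \,\preceq\,
  C\Bigl(\frac1\tau+\frac{\log(1/\delta)}{\tau^{3/4}}\Bigr)\,\mathcal E\,.
\]
We average in $\ell$, integrate in time, and use Proposition~\ref{propcoer} and the
bound at time $\tau_1$. By Gr\"onwall's lemma, there is a universal $c_*>0$ such
that
\[
  \mathcal E(\tau) \,\le\, C\tau_1^{-C}\delta^{c_*}\exp\Bigl(C\log\frac1{\tau_1}
  +C\tau_0^{1/4}\log\frac1\delta\Bigr) \,\le\, C\,\delta^{\,c_*-C'\kappa-C'\tau_0^{1/4}}
\]
on $[\tau_1,\tau_2]$. The constant $C'$ depends neither on $\kappa$ nor on $\tau_0$.
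We fix $\tau_0$ and $\kappa\le c_*/200$ so small that
$C'(\kappa+\tau_0^{1/4})\le c_*/4$. Then $\mathcal E\le\delta^{c_*/2}$ for small
$\delta$. This strictly improves \eqref{boot}, so $\tau_2=\tau_0$. By
Lemma~\ref{lemel} and \eqref{init}, with $c=c_*/5$,
\begin{equation}\label{final}
  \|w\|_2+\|x_2w\|_1+|U-V| \,\le\, \delta^{c}\,, \qquad 0<\tau\le\tau_0\,.
\end{equation}
Lemma~\ref{lemL1} turns this into a bound in $L^1$, and the proof of
Theorem~\ref{thmB} is complete. \qed

\appendix
\section{}

\subsection{Division by the gradient of the stream function}

\begin{lemma}\label{lemdiv}
Let $e$ be even in $x_1$ and odd in $x_2$, with $e(x_c)=0$. Consider the equation
$X\cdot\nabla\psi_0=e$ in a fixed neighborhood of $\bar A_0$, for a vector field $X$
that is supported in $\bar B$ and commutes with both reflections.
\begin{itemize}
\item[i)] If $e$ is smooth and tame, there is a smooth tame solution, linear in $e$.
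The bounds $|\nabla^je|\lesssim\varrho^{-j}$ imply $|\nabla^jX|\lesssim\varrho^{1-j}$.
\item[ii)] There is a tame linear operator $\cM$ on $C^{2,1/2}$ such that $X=\cM e$ is
a solution, with $X\in C^{1,1/2}\cap W^{2,3}$ and
$\nabla\psi_0\otimes\nabla^2X\in C^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use a symmetric partition of unity, at the scale $\sqrt\tau$ near $x_c$. Away
from the critical points we take $X=e\nabla\psi_0/|\nabla\psi_0|^2$. The function $e$
vanishes at each critical point, and $\mathsf z=\nabla\psi_0$ is a local coordinate
there. We can thus take $X=\int_0^1(\nabla_{\mathsf z}e)(s\mathsf z)\dd s$. This
proves i).

For ii), we apply this formula only to the second order Taylor polynomial of $e$ at
the critical point. For the remainder $\tilde e$ we take
$\tilde e\,\nabla\psi_0/|\nabla\psi_0|^2$. At distance $s$ from the point, the
derivatives of order $j\le2$ of this field are $\cO(s^{3/2-j})$, with the matching
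H\"older bound on dyadic annuli. As $|\nabla\psi_0|=\cO(s)$, the claim follows. All
constants are polynomial in $1/\tau$, and the critical points do not move in the
transported coordinates of Section~\ref{ssec23}.
\end{proof}

\subsection{Interior regularity}

\begin{lemma}\label{lemint}
Let $h_0>0$. For the solution given by Proposition~\ref{propexist}, every spatial
derivative of $\bo$, $\bp$ and $f$ is bounded by a negative power of $\tau$ on
$\{\bp\ge h_0\}$.
\end{lemma}

\begin{proof}
We argue by induction on $j\ge0$, decreasing the domain and the exponent $\alpha$
slightly at each step. Assume that $\bo\in C^{j,\alpha}$, as is the case for $j=0$.
Then $\bp\in C^{j+2,\alpha}$.

There is a Morse coordinate $\mathsf z\in C^{j+1,\alpha}$ with $m-\bp=|\mathsf z|^2$.
Indeed, a smooth change of variable reduces the Taylor polynomial of order $j+2$ of
$m-\bp$ to $|\mathsf z_0|^2$. If $e$ is the remainder, we take
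$\mathsf z=\mathsf z_0(1+e/|\mathsf z_0|^2)^{1/2}$.

Let $J_1(\mathsf z)$ and $J_2(\mathsf z)$ be the means of the Jacobian
$\partial x/\partial\mathsf z$ over the circle and over the disk of radius
$|\mathsf z|$. Both are $C^{j,\alpha}$, and $T=\pi J_1$. The field $\mathsf zJ_2$ is
$C^{j+1,\alpha}$, being a gradient with divergence $2J_1$. So the coordinate
$\mathsf x=\mathsf z\sqrt{J_2}$, for which $a=\pi|\mathsf x|^2$, is $C^{j+1,\alpha}$.
Away from $x_c$ the same regularity of $T$ and $a$ is immediate.

By \eqref{AVa}, the radial function $\omega^\sharp(\mathsf x)=\bo(x)$ solves
\[
  \partial_\tau\omega^\sharp=\dv\bigl(\mathsf k\nabla\omega^\sharp\bigr)\,, \qquad
  \mathsf k=\frac{TM}{4\pi a}\,,
\]
and $\mathsf k\ge1$ by the isoperimetric inequality. As $M/a$ is the mean of
$\omega^\sharp$ over a disk, $\mathsf k\in C^{j,\alpha}$. By Lemma~\ref{lemwave},
$\mathsf k$ is H\"older continuous in time, and by interpolation so are its
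derivatives up to order $j$. The interior Schauder estimates for equations in
divergence form \cite{Li} give $\omega^\sharp\in C^{j+1,\alpha}$, hence
$\bo\in C^{j+1,\alpha}$. Applying them on cylinders whose size is a power of $\tau$
keeps all bounds polynomial. Finally, $f(m-|\mathsf z|^2)$ is a smooth radial
function, so $f$ is smooth up to $h=m$.
\end{proof}

\subsection{The mass of the wake}

\begin{lemma}\label{lemL1}
If \eqref{final} holds with $4\kappa\le c\le1$, then $\|w\|_1\lesssim\delta^{c/4}$ on
$(0,\tau_0]$.
\end{lemma}

\begin{proof}
By \eqref{init} we may assume that $\tau\ge\tau_1$. Let $\lambda=\delta^{c/2}$. The
integral of $|w|$ over $B\cup\{x_2>\lambda\}$ is $\cO(\lambda)$. Since
$\|u\|_\infty\lesssim\tau^{-1/2}$, we have $\int|x|\,\omega\lesssim1/\delta$. So the
mass in $\{|x|>\delta^{-2}\}$ is $\cO(\delta)$.

For the remaining strip, take $q=1+c/20$. The $L^q$ energy identity and Hardy's
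inequality give
\[
  \int_{\tau_1}^{\tau_0}\!\!\int\frac{\omega^q}{x_2^2} \,\lesssim\,
  \int_{\tau_1}^{\tau_0}\|\nabla\omega^{q/2}\|_2^2 \,\lesssim\, \tau_1^{1-q}\,.
\]
By H\"older's inequality, the time integral of the mass in the strip is at most
\[
  C(\lambda^2\tau_1^{1-q})^{1/q}\,\delta^{-2(q-1)/q} \,\lesssim\, \lambda\,.
\]
Thus $\int_0^{\tau_0}\|w\|_1\dd\tau\lesssim\lambda$.

The mass of $\omega$ is nonincreasing, and that of $\bo$ is Lipschitz by
\eqref{circ}. Averaging over $[\tau-\sqrt\lambda,\tau]$, we get
$\int w(\cdot,\tau)\le C\sqrt\lambda$. As $w\ge0$ outside $B$, we conclude that
$\|w\|_1\le\int w+2\|w\|_{L^1(B)}\lesssim\sqrt\lambda$.
\end{proof}

\end{document}
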